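\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\pq}{\preccurlyeq}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\tl}{tl}

\title[Complex reflection arrangements are $K(\pi,1)$: a short proof]
{A short proof that finite complex reflection arrangements are $K(\pi,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
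Bessis proved that the complement of the reflecting hyperplanes of a finite
complex reflection group is aspherical. His argument rests on two facts about
Coxeter elements, a count of factorizations and a lattice property, which were
checked type by type and partly by computer. We give a short proof that needs
no such verification. The count is replaced by an application of Liouville's
theorem. The lattice property is obtained by induction, from the radial
retraction of the hyperplane complement onto a small ball. One explicit homotopy
then handles all well-generated groups together with their regular eigenspaces.
The Shephard--Todd list is used only in the final reduction to this situation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Notation}

Throughout, $V$ is a complex vector space of dimension $n$ and
$W\subseteq\GL(V)$ is a finite group generated by complex reflections. We fix an
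invariant Hermitian form. The complement of the reflecting hyperplanes is
$V^{\reg}$. For a subset $A$ of $V$ or of $W\backslash V$, we write $A^{\reg}$
for its regular part. We put $V^w:=\ker(w-1)$, and we denote by $Z_v$ the
subspace fixed by the stabilizer $W_v$ of $v\in V$.

Deck transformations act on the left. The \emph{monodromy} of a loop, at a lift
$\tx$ of its basepoint, is the deck transformation taking $\tx$ to the endpoint
of the lifted loop.

\section*{Introduction}

The purpose of this article is to give a new proof of the following result.

\begin{theo}[Bessis, \cite{bessis}]\label{main}
For every finite complex reflection group, $V^{\reg}$ has a contractible
universal cover.
\end{theo}

For real groups the statement was conjectured by Brieskorn and proved by Deligne,
\cite{deligne}. Work of Nakamura, \cite{nakamura}, and of Orlik--Solomon,
\cite{os88}, left open the six groups $G_{24}$, $G_{27}$, $G_{29}$, $G_{31}$,
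$G_{33}$, $G_{34}$. Bessis settled them by studying \emph{duality groups}, the
irreducible groups whose degrees and codegrees satisfy $d_j+d_j^*=d_n$. By an
observation of Orlik--Solomon, \cite{os80}, these are exactly the irreducible
well-generated groups.

His proof has two combinatorial inputs. The first is that the reduced reflection
factorizations of a Coxeter element form one Hurwitz orbit, of size
$n!\,d_n^n/|W|$ (\cite[Proposition 7.6]{bessis}). The second is that generalized
non-crossing partitions form a lattice (\cite[Lemma 8.6]{bessis}). For real
groups, both have case-free proofs, see \cite{cd} and \cite{bw08}. For the
exceptional complex groups, the proofs known to us are computer verifications;
the role of the first input is discussed in \cite{douvropoulos}. The group
$G_{31}$ requires, in addition, a theory of divided Garside categories.

We use none of this, and none of the earlier cases of Theorem \ref{main}.
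Sections \ref{sec:matrix}--\ref{sec:cover} contain a case-free proof of:

\begin{theo}\label{eigen}
Let $W$ be a duality group, let $w\in W$ and let $\zeta$ be a root of unity.
If $V^{\reg}\cap\ker(w-\zeta)$ is non-empty, then its universal cover is
contractible.
\end{theo}

This contains Theorems 0.2 (take $w=\zeta=1$) and 0.3 of \cite{bessis}.
Theorem \ref{main} is deduced from it in Section \ref{sec:end}.

\smallskip\noindent{\bf General strategy.}
The framework is that of Bessis: the discriminant matrix, the
Lyashko--Looijenga map, labels in the braid group, a lattice of simple elements,
and the nerve of an open covering. Everything we need about these objects is
proved below. A point of $W\backslash V$ has $n$ eigenvalues, and it is regular
when none of them is $0$. Rays issued from $0$ cut the plane into sectors, and
each sector is given a label in the braid group $B$. The labels form a finite
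poset $S$. The difficulty lies in two statements about labels.

\smallskip\noindent{\bf Rigidity.}
The first is that labels determine connected components
(Proposition \ref{rigid}). This is where \cite{bessis} uses the count of
factorizations. We compare two algebraic curves in $V$ having the same
monodromy, and conclude by Liouville's theorem, as one does for uniqueness in a
Riemann--Hilbert problem.

\smallskip\noindent{\bf The lattice property.}
The second is that $S$ is a lattice (Theorem \ref{lattice}), and its proof is the
main new point. The elements below $a\in S$ generate a local fundamental group
$B_a$, carried by a small ball in $V$. Suppose that $a$ and $a'$ are distinct
minimal upper bounds of a set. After possibly exchanging them, the radial
retraction onto the first ball sends the pure part of $B_{a'}$ into a strictly
smaller local subgroup of $B_a$. By induction $B_a$ is a lattice, and a meet in
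$B_a$ then produces an upper bound strictly below $a$.

\smallskip\noindent{\bf The universal cover.}
Once $B$ is known to be a lattice, each point of the universal cover gives a
non-decreasing step function from $\R$ to $B$. The contraction takes its meet
with a fixed function that slides to $-\infty$. This operation respects the
symmetries that define regular eigenspaces, so they need no separate treatment.

\smallskip\noindent{\bf By-products.}
We obtain a case-free proof that the braid group of a duality group is a Garside
group (Theorem \ref{lattice} and Proposition \ref{garside}). Our poset $S$ is
defined geometrically. We neither prove nor use its identification, made in
\cite{bessis}, with an interval for the reflection order on $W$.

\smallskip\noindent{\bf Related work.}
Lemmas \ref{flat} and \ref{etale} follow \cite{bessis} and \cite{looijenga}. The
proof in \cite{bessis} that the Lyashko--Looijenga map is finite was repaired by
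Douvropoulos, \cite{douvropoulos}; that result is part of
Proposition \ref{diag}. The vector fields of Section \ref{sec:flow} belong to the
flat structure studied in \cite{kms} and \cite{konishi}, where the eigenvalues are
canonical coordinates. In type $A$, deformations that move critical values are
used by Dougherty--McCammond, \cite{dm}. Lemma \ref{wall} is the linear algebra of
Brady--Watt, \cite{bw02}.

Local braid groups appear in \cite{bmr}. The retraction onto a localized
arrangement is classical; it underlies Oka's lemma, see \cite{paris}.
Gonz\'alez-Meneses and Marin, \cite{gm}, deduce results on intersections of local
subgroups from known Garside structures, whereas we argue in the opposite
direction. Contractions based on the lattice structure of a Garside group go back
to \cite{deligne}, \cite{bestvina} and \cite{cmw}, and spaces of monotone
functions are used in a similar way by Haettel, \cite{haettel}. The appendix is
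standard Garside theory, as in \cite{michel} and \cite{bdm}.

\section{Duality groups and the discriminant matrix}\label{sec:matrix}

We use three classical results.

\begin{itemize}
\item[(a)] (See \cite[Chapter 6]{ot}.) The invariant algebra is freely generated by
homogeneous polynomials $f_1,\dots,f_n$ of degrees $d_1\le\dots\le d_n$, and
$f:V\to X:=\C^n$ is the quotient by $W$. Over this algebra, the equivariant
polynomial maps $V\to V^*$ have basis $df_1,\dots,df_n$. The equivariant
polynomial maps $V\to V$ have a homogeneous basis $\xi_1,\dots,\xi_n$, where
$\deg\xi_j=d_j^*+1$ and $d_1^*\ge\dots\ge d_n^*$.
\item[(b)] (Steinberg, \cite{steinberg}.) The space $Z_v$ is the intersection of
the reflecting hyperplanes through $v$, and $W$ acts freely on $V^{\reg}$.
\item[(c)] (Lehrer--Springer; case-free proof in \cite{lm}.) If $d$ divides as many
degrees as codegrees, then some element of $W$ has an eigenvector in $V^{\reg}$
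with eigenvalue $e^{2\pi\ii/d}$.
\end{itemize}

Until the end of Section \ref{sec:cover}, $W$ is a non-trivial duality group and
$h:=d_n$. Since $W$ is irreducible, $d_1\geq2$. By Schur's lemma, $\xi_n$ is a
non-zero multiple of the identity, $d_n^*=0$, and $d_j^*>0$ for $j<n$. Hence
$0<d_j,d_j^*<h$ for $j<n$.

Scalars act on $X$ by $\lambda\cdot f(v):=f(\lambda v)$. Let
$\e:=(0,\dots,0,1)\in X$. By (c) with $d=h$, there are $c\in W$ and
$v_1\in V^{\reg}$ with $cv_1=e^{2\pi\ii/h}v_1$. The invariants
$f_1,\dots,f_{n-1}$ must vanish at $v_1$, so we may rescale to have $f(v_1)=\e$.
The forms $df_j(v_1)$ are a basis of $V^*$, and
$df_j(v_1)\circ c=e^{2\pi\ii(1-d_j)/h}df_j(v_1)$. As $2\le d_j\le h$, we get
\begin{equation}\label{nofix}
V^c=0.
\end{equation}

The \emph{discriminant matrix} $U$ is the polynomial matrix on $X$ such that the
$k$-th column of $U(f(v))$ is $df_v(\xi_k(v))$. Its entry $U_{jk}$ has weight
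$d_j+d_k^*$. By interpolating on the orbit of $v$ and averaging, every
$W_v$-fixed element of $V$ or $V^*$ is the value at $v$ of an equivariant
polynomial map. So the $\xi_k(v)$ span $Z_v$, and $df_v$ is injective on $Z_v$.
Therefore
\begin{equation}\label{corank}
\dim\ker U(f(v))=\codim Z_v.
\end{equation}

\begin{lemma}\label{flat}
One may choose the $\xi_k$ so that $U(x+z\e)=U(x)+z$ for all $x\in X$, $z\in\C$.
\end{lemma}

\begin{proof}
The entries of $U$ have weights strictly between $0$ and $2h$. So $U(0)=0$ and
$U=U_0+x_nU_1$, with $U_0$ and $U_1$ independent of $x_n$. The entry $(U_1)_{jk}$
has weight $d_j-d_k$, so $\det U_1$ is a constant. This constant is $\det U(\e)$,
which is non-zero by \eqref{corank}. Replace the row $(\xi_1,\dots,\xi_n)$ by its
product with $U_1^{-1}$. This is again a homogeneous basis with the same degrees,
and $U$ becomes $U_0U_1^{-1}+x_n$.
\end{proof}

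We make this choice. Let $\sigma(x)$ be the multiset of eigenvalues of $U(x)$,
which we also call the eigenvalues of $x$. Up to sign, $\sigma$ is the extended
Lyashko--Looijenga map of \cite{bessis}. We have
\[
x-z\e\in X^{\reg}\iff z\notin\sigma(x),\qquad
\sigma(\lambda\cdot x)=\lambda^h\sigma(x).
\]
The map $z\mapsto x-z\e$ is the \emph{line of $x$}. Outside $\sigma(x)$, it lifts
to a multivalued holomorphic map $v(z)$ with values in $V^{\reg}$.

\begin{prop}\label{diag}
Let $x\in X$.
\begin{itemize}
\item[(i)] The matrix $U(x)$ is diagonalizable.
\item[(ii)] Let $p\in\C$, and let $w\in W$ be the monodromy around $p$ of a branch
of $v(z)$. This branch has a limit $v_p$ at $p$. We have $V^w=Z_{v_p}$, and the
codimension of this space is the multiplicity of $p$ in $\sigma(x)$.
\item[(iii)] We have $\sigma(x)=\{0,\dots,0\}$ only for $x=0$. The map $\sigma$ is
proper and has finite fibers.
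\end{itemize}
\end{prop}

\begin{proof}
The preimage in $V$ of a small neighbourhood of $x-p\e$ is a disjoint union of
small neighbourhoods of the points of $f^{-1}(x-p\e)$. Over a small punctured
disc, the branch stays in one of them. So $v_p$ exists, $w$ fixes it, and
$Z_{v_p}\subseteq V^w$.

Take loops around the distinct eigenvalues $p_1,\dots,p_k$, with monodromies
$w_1,\dots,w_k$, whose product is a large positive circle. Scaling $x$ to $0$
deforms the image of this circle, within $X^{\reg}$, to a circle in $\C^\times\e$.
So $w_1\cdots w_k$ is conjugate to $c$. By \eqref{nofix} and \eqref{corank},
\[
n\le\sum_j\codim V^{w_j}\le\sum_j\codim Z_{v_{p_j}}
=\sum_j\dim\ker(U(x)-p_j)\le n.
\]
Equality holds throughout, which gives (i) and (ii).

If $x=f(v)$ has no non-zero eigenvalue, then $U(x)=0$, so $v\in Z_v=0$. The
coefficients of the characteristic polynomial of $U$ are thus weighted homogeneous
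polynomials whose only common zero is $0$. Hence $\sigma$ is proper. Its fibers
are compact affine varieties, so they are finite.
\end{proof}

\section{Moving the eigenvalues}\label{sec:flow}

Tangent vectors to $X=\C^n$ are viewed as columns, on which $U$ acts.

\begin{lemma}\label{etale}
The points with $n$ distinct eigenvalues form a non-empty Zariski open set. On
this set the eigenvalues $u_1,\dots,u_n$, viewed as local functions, satisfy
\[
du_j(\e)=1,\qquad du_j\circ U=u_j\,du_j,
\]
and $\sigma$ is a covering map onto the space of $n$-element subsets of $\C$.
\end{lemma}

\begin{proof}
By Proposition \ref{diag}, a point with a multiple eigenvalue lies in $f(Z)+\C\e$
for some intersection $Z$ of reflecting hyperplanes with $\codim Z\ge2$. These
finitely many sets have dimension less than $n$.

We have $u_j(x+z\e)=u_j(x)+z$. This gives the first formula, and reduces the second
to the case $u_j(x)=0$. Then $x=f(v)$, where $Z_v$ is a hyperplane. The function
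$u_j\circ f$ vanishes on $Z_v$ near $v$, and the columns of $U(x)$ lie in
$df_v(Z_v)$. So $du_j\circ U(x)=0$.

The $du_j$ are eigenvectors for distinct eigenvalues, hence independent. So
$\sigma$ is here a proper local homeomorphism.
\end{proof}

For an open set $O\subseteq\C$, put $X_O:=\{x\in X\mid\sigma(x)\subseteq O\}$.

\begin{prop}\label{flow}
Let $O$ be a disjoint union of simply connected domains $O_1,\dots,O_k\neq\C$,
and mark a point $p_j$ in each $O_j$. Call $x\in X_O$ a \emph{center} if all its
eigenvalues are marked points. There are finitely many centers. Each connected
component of $X_O$ contains exactly one, and is contracted onto it by a flow.
\end{prop}

\begin{proof}
Let $\psi_j$ be a conformal map from $O_j$ onto the unit disc with
$\psi_j(p_j)=0$. Define $\phi$ on $O$ by $\phi:=-\psi_j/\psi_j'$ on $O_j$. The flow
of $\phi(z)\partial_z$ multiplies $\psi_j$ by $e^{-t}$. By Cauchy's formula,
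\[
\eta(x):=\phi(U(x))\,\e
\]
is a holomorphic vector field on $X_O$. Where the eigenvalues are distinct, Lemma
\ref{etale} gives $du_j(\eta)=\phi(u_j)$. So $d\sigma$ maps $\eta$ to the vector
field induced by $\phi(z)\partial_z$ on the manifold of multisets in $O$. By
continuity this holds on all of $X_O$. Thus, along a trajectory of $\eta$, each
eigenvalue follows the flow of $\phi(z)\partial_z$. Since $\sigma$ is proper,
trajectories exist for all $t\geq0$.

The fibers of $\sigma$ are finite, so the centers are finite in number and
stationary. Choose small disjoint neighbourhoods of them. By properness, any point
whose eigenvalues are close enough to the marked points lies in one of these
neighbourhoods. So a compact connected subset of $X_O$ eventually stays in a single
one. On each component, the flow therefore converges to a single center,
uniformly on compact sets.
\end{proof}

The marked points are arbitrary. We may therefore \emph{slide} all the eigenvalues
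lying in $O_j$ to any chosen point of $O_j$, without leaving the component.

\section{Labels}\label{sec:labels}

Let $\tX$ be the universal cover of $V^{\reg}$. Its deck group over $X^{\reg}$ is
the braid group $B$. Its deck group over $V^{\reg}$ is the pure braid group
$P=\ker(B\to W)$. We let $B$ act on $V$ through $W$, and we put
$\ell(g):=\codim V^g$ for $g\in B$.

For $\theta\in\R$, let $r_\theta$ be the multiplication by $e^{-\ii\theta/h}$ on
$V$. This flow descends to $X$, and it lifts to a flow on $\tX$ commuting with
$B$. Put
\[
R_\theta:=-e^{-\ii\theta}\R_{\geq0},\qquad
X_\theta:=X_{\C\setminus R_\theta}=r_\theta X_0\subseteq X^{\reg}.
\]
If we mark $1$ in $\C\setminus R_0$, the only center is $\e$, by Proposition
\ref{diag}(iii). So $X_0$ is contractible. Let $\iota_0:X_0\to\tX$ be a section with
$\iota_0(\e)$ above $v_1$, and let $\iota_\theta:=r_\theta\iota_0r_{-\theta}$, a
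section over $X_\theta$. For $x\in X_\theta\cap X_{\theta'}$, define
$g_{\theta,\theta'}(x)\in B$ by
\[
\iota_\theta(x)=g_{\theta,\theta'}(x)\,\iota_{\theta'}(x).
\]
This element is locally constant in $(\theta,\theta',x)$, and
$g_{\theta,\theta'}g_{\theta',\theta''}=g_{\theta,\theta''}$. The element
$\delta:=g_{\theta,\theta+2\pi}(x)$ depends neither on $\theta$ nor on $x$. Its
image in $W$ is $c$.

For $\theta<\theta'\le\theta+2\pi$, let $\Sigma(\theta,\theta')$ be the open sector
swept by the $R_t$ with $\theta<t<\theta'$. The \emph{loop around the sector} leaves
$0$ along $R_\theta$, crosses the sector on a large circular arc, and returns along
$R_{\theta'}$. At a point $z\in R_t$ of this loop we have $x-z\e\in X_t$, and
$\iota_t(x-z\e)$ is a continuous lift from $\iota_\theta(x)$ to
$\iota_{\theta'}(x)$. Hence:
\begin{equation}\label{mono}
\parbox{0.8\textwidth}{the monodromy of the line of $x$ around
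$\Sigma(\theta,\theta')$, at either $\iota_\theta(x)$ or $\iota_{\theta'}(x)$, is
$g_{\theta,\theta'}(x)^{-1}$.}
\end{equation}

\begin{defi}
A \emph{system of rays} is a sequence $\theta_0<\dots<\theta_k=\theta_0+2\pi$. Let
$O$ be the union of its $k$ sectors. The \emph{label} of $x\in X_O$ is
\[
\bigl(g_{\theta_0,\theta_1}(x),\dots,g_{\theta_{k-1},\theta_k}(x)\bigr)\in B^k.
\]
We denote by $\CD_k$ the set of all labels.
\end{defi}

The entries of a label have product $\delta$. The label is constant on each
component of $X_O$.

\begin{lemma}\label{basic}
The set $\CD_k$ is finite and does not depend on the system of rays. If $x$ has
label $(g_1,\dots,g_k)$, then its $j$-th sector contains exactly $\ell(g_j)$
eigenvalues, and $\ell(g_j)=0$ only if $g_j=1$. Multiplying two adjacent entries
of a label, or inserting an entry $1$, gives a label. The \emph{rotation}
\[
(g_1,\dots,g_k)\mapsto(g_2,\dots,g_k,\delta^{-1}g_1\delta)
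\]
permutes $\CD_k$.
\end{lemma}

\begin{proof}
Mark a point on the bisector of each sector. Every label is the label of a center,
so $\CD_k$ is finite. If two systems of rays are close enough, we can deform one
into the other without meeting the marked points of either. So $\CD_k$ is a
locally constant function on the connected space of systems.

For a center, the number of eigenvalues in a sector is $\ell(g_j)$ by \eqref{mono}
and Proposition \ref{diag}(ii). An empty sector has trivial label by local
constancy. The three operations come from deleting a ray, doubling a ray, and
passing to the system $\theta_1<\dots<\theta_k<\theta_1+2\pi$.
\end{proof}

\begin{prop}[rigidity]\label{rigid}
Fix a system of rays. If the labels of $x,x'\in X_O$ have the same image in $W^k$,
then $x$ and $x'$ lie in the same component of $X_O$.
\end{prop}

\begin{proof}
After a rotation, $\theta_0=0$. We may assume that $x$ and $x'$ are centers for
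marked points $p_1,\dots,p_k$, and we prove that $x=x'$. Let $v(z)$ and $v'(z)$ be
the lifts to $V^{\reg}$ of their lines, over $\C\setminus\{p_1,\dots,p_k\}$,
starting from the images of $\iota_0(x)$ and $\iota_0(x')$. The loops around the
sectors $\Sigma(0,\theta_j)$ generate the fundamental group of this domain. So
$v$ and $v'$ have the same monodromy, by \eqref{mono}. Write
\[
v'(z)=\sum_j q_j(z)\,\xi_j(v(z)).
\]
Since the $\xi_j$ are equivariant, the holomorphic column $q=(q_j)$ is
single-valued.

Let $p$ be a marked point. Follow corresponding branches to their limits $v_p$ and
$v'_p$, and let $w$ be their common local monodromy. By Proposition
\ref{diag}(ii), we have $v'_p\in V^w=Z_{v_p}$. So $v'_p=\sum q^0_j\xi_j(v_p)$ for a
constant column $q^0$. Then
\[
(U(x)-z)(q(z)-q^0)=df_{v(z)}\Bigl(v'(z)-\sum_j q_j^0\xi_j(v(z))\Bigr)
\longrightarrow0\qquad(z\to p).
\]
As $U(x)$ is diagonalizable, $(U(x)-z)^{-1}$ has at most a simple pole at $p$.
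Hence $(z-p)q(z)\to0$, and the singularity is removable. So $q$ is entire.

For large $z\in R_t$, with $0\le t\le2\pi$, continue both lifts along $R_0$ and a
circular arc. Put $\lambda:=|z|^{1/h}e^{-\ii t/h}$, so that $\lambda^h=-z$. Then
$v(z)$ is the image of $\iota_t(x-z\e)$, and $\lambda^{-1}v(z)$ is the image of
$\iota_0(\lambda^{-1}\cdot x+\e)$. It tends to $v_1$ as $z\to\infty$, and so does
$\lambda^{-1}v'(z)$. By homogeneity,
\[
\lambda^{-1}v'(z)=\sum_j q_j(z)\lambda^{d_j^*}\,\xi_j(\lambda^{-1}v(z)).
\]
The $\xi_j(v_1)$ form a basis of $V$, and $\xi_n=\mu\cdot\mathrm{id}$ with
$\mu\ne0$. So $q_j\to0$ for $j<n$, and $q_n\to\mu^{-1}$. By Liouville's theorem,
$v'=v$.
\end{proof}

\begin{prop}[substitution]\label{subst}
Let $1\le j<k$, and put $a:=g_1\cdots g_j$ and $b:=g_{j+1}\cdots g_k$. If
$(g_1,\dots,g_j,b)$ and $(a,g_{j+1},\dots,g_k)$ are labels, then so is
$(g_1,\dots,g_k)$.
\end{prop}

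\begin{proof}
Fix a system $\theta_0<\dots<\theta_k$, and put $\Sigma:=\Sigma(\theta_0,\theta_j)$
and $\Sigma':=\Sigma(\theta_j,\theta_k)$. Let $x$ and $x'$ have the two given labels,
for the two evident subsystems. After a small perturbation, each has $n$ distinct
eigenvalues. By Proposition \ref{rigid}, they lie in the same component of
$X_{\Sigma\cup\Sigma'}$. Removing a complex hypersurface does not disconnect it, so
it contains a path $x_t$ from $x_0=x$ to $x_1=x'$ with distinct eigenvalues
throughout. By Lemma \ref{etale}, there is a path $y_t$ with $y_0=x$ and
\[
\sigma(y_t)=(\sigma(x)\cap\Sigma)\cup(\sigma(x_t)\cap\Sigma').
\]

Consider the monodromies of the lines of these points along loops based at $0$,
computed on the sheet $\iota_{\theta_j}$. The monodromy along a fixed loop does not
change as long as no eigenvalue meets the loop. So $y_t$ and $x$ have the same
monodromy on loops in $\overline{\Sigma}$. On loops in $\overline{\Sigma'}$, the points
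$y_t$ and $x_t$ have the same monodromy for $t=0$. This condition is open and closed
in $t$, because loops generating $\pi_1(\overline{\Sigma'}\setminus\sigma(x_t),0)$
still generate it at nearby times. So it holds for $t=1$. By \eqref{mono}, the label
of $y_1$ is $(g_1,\dots,g_k)$.
\end{proof}

\section{Simple elements}\label{sec:simple}

\begin{defi}
An element of $B$ is \emph{simple} if it is an entry of a label. The set of simple
elements is $S$. A sequence $(a_1,\dots,a_k)$ is \emph{composable} if
$(a_1,\dots,a_k,(a_1\cdots a_k)^{-1}\delta)$ is a label. We write $a\pq b$ if
$(a,a^{-1}b)$ is composable, and we put $[1,a]:=\{u\in S\mid u\pq a\}$.
\end{defi}

By Lemma \ref{basic}, consecutive entries of a label are composable, $S$ is finite,
and the labels are the composable sequences with product $\delta$. We also have
the following \emph{associativity}:
\begin{equation}\label{assoc}
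\parbox{0.8\textwidth}{a sequence is composable if and only if a given block of
consecutive terms is composable and the sequence obtained by replacing the block
by its product is composable.}
\end{equation}
One implication is Lemma \ref{basic}. For the other, rotate the product of the block
to the first position, apply Proposition \ref{subst}, and rotate back.

The function $\ell$ is additive on composable sequences, since it counts
eigenvalues. So $\pq$ is a partial order on $S$, with least element $1$ and
greatest element $\delta$. If $(a,b)$ is composable, the inclusion
$V^a\cap V^b\subseteq V^{ab}$ and the additivity of $\ell$ give
\begin{equation}\label{inter}
V^{ab}=V^a\cap V^b.
\end{equation}

\begin{lemma}\label{wall}
A simple element $a$ is determined by the subspace $V^a$.
\end{lemma}

\begin{proof}
Let $b:=a^{-1}\delta$. By \eqref{nofix} and \eqref{inter}, $V=V^a\oplus V^b$. On $V^b$
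the maps $a$ and $c$ agree, so $(c-1)V^b\subseteq(a-1)V=(V^a)^\perp$. Comparing
dimensions, $V^b=(c-1)^{-1}(V^a)^\perp$. So $V^a$ determines $V^b$. It then determines
the image of $a$ in $W$, which is the identity on $V^a$ and $c$ on $V^b$. By
Proposition \ref{rigid}, this image determines the label $(a,b)$.
\end{proof}

\section{Local braid groups}\label{sec:local}

\begin{lemma}\label{bound}
Let $O$ be a finite disjoint union of open discs, one of which, $D$, is centered at
$0$. Let $I=[\alpha,\alpha']$, with $0<\alpha'-\alpha<2\pi$, be such that the rays
$R_\theta$, $\theta\in I$, miss the other discs. Let $N$ be a component of $X_O$.
\begin{itemize}
\item[(i)] The sets $N\cap X_\theta$, $\theta\in I$, are connected and cover
$N^{\reg}$.
\item[(ii)] Among the elements $g_{\theta,\theta'}(y)$, for $\theta\le\theta'$ in $I$
and $y\in N\cap X_\theta\cap X_{\theta'}$, there is a greatest one $a$ for $\pq$.
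The number of eigenvalues in $D$ of any point of $N$ is $\ell(a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Mark the other discs once and for all. Let $y_p$ be the center of $N$ when $D$ is
marked at $p$.

(i) Fix $p\in D\setminus R_\theta$. A component of $N\cap X_\theta$ is a component of
$X_{O\setminus R_\theta}$. It contains a center, which must be $y_p$. The covering
assertion holds because a point has finitely many eigenvalues.

(ii) Fix $p\in D\cap\Sigma(\alpha,\alpha')$ and put $a:=g_{\alpha,\alpha'}(y_p)$. Its
length is as stated. Consider another value $g_{\theta,\theta'}(y)$. By local
constancy, we may assume that $\alpha<\theta<\theta'<\alpha'$. The rays $R_\theta$ and
$R_{\theta'}$ cut $D$ into two pieces. Slide the eigenvalues in one piece to a point
of $\Sigma(\theta,\theta')$, and those in the other to a point of
$\Sigma(\theta',\alpha')$. This does not change $g_{\theta,\theta'}(y)$, and now
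\[
g_{\theta,\theta'}(y)=g_{\alpha,\theta'}(y)\pq g_{\alpha,\alpha'}(y).
\]
Sliding within $D\cap\Sigma(\alpha,\alpha')$ takes $y$ to $y_p$. So
$g_{\alpha,\alpha'}(y)=a$.
\end{proof}

For the rest of this section, let
\[
D:=\{|z|<1\},\qquad O:=D\cup\{|z-3|<1\},\qquad I:=[-\pi/2,\pi/2].
\]
The sector $\Sigma(-\pi/2,\pi/2)$ is the left half-plane. Let $a\in S$. By Propositions
\ref{flow} and \ref{rigid}, exactly one point has eigenvalues in $\{-1/2,3\}$ and
satisfies $g_{-\pi/2,\pi/2}=a$. Let $N_a$ be its component in $X_O$. The element
attached to $N_a$ by Lemma \ref{bound} is $a$.

Let $B_a$ and $B_a^+$ be the subgroup and the submonoid of $B$ generated by $[1,a]$.

\begin{lemma}\label{balanced}
For every $u\pq a$, there is $y\in N_a$ with $g_{-\pi/2,0}(y)=u$ and
$g_{0,\pi/2}(y)=u^{-1}a$. The map $u\mapsto u^{-1}a$ permutes $[1,a]$. We have
$a^{-1}B_a^+a=B_a^+$, and each $g\in B_a$ satisfies $ga^k\in B_a^+$ for large $k$.
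\end{lemma}

\begin{proof}
Use the rays $-\pi/2,0,\pi/2$. Mark the two left quadrants inside $D$, and the right
half-plane at $3$. Let $y$ be the center with label $(u,u^{-1}a,a^{-1}\delta)$.
Sliding its eigenvalues in the left half of $D$ to $-1/2$ shows that $y\in N_a$.

By Lemma \ref{bound}, $u^{-1}a\pq a$. So $u\mapsto u^{-1}a$ is an injection of the
finite set $[1,a]$ into itself. Its square is $u\mapsto a^{-1}ua$, which therefore
permutes $[1,a]$. The last assertion follows by writing $u^{-1}=(u^{-1}a)a^{-1}$.
\end{proof}

Let $G_a$ be the abstract group with one generator $[u]$ for each $u\pq a$, and
relations
\begin{equation}\label{rel}
[u][u']=[uu']\qquad\text{whenever $(u,u')$ is composable and $uu'\pq a$.}
\end{equation}

We say that a closed ball $\Omega$ centered at $v\in V$ is \emph{small} if it meets
only the reflecting hyperplanes through $v$, and is disjoint from $w\Omega$ for
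$w\notin W_v$. Let $\kappa:V\to\Omega$ be the radial retraction. On each ray from $v$,
it multiplies the equations of the hyperplanes through $v$ by positive numbers.
Hence
\begin{equation}\label{retract}
\kappa\text{ restricts to a retraction }V^{\reg}\to\Omega^{\reg}.
\end{equation}

\begin{prop}\label{local}
Let $a\in S$. We compute monodromies in $N_a^{\reg}$ on the sheet
$\iota_0(N_a\cap X_0)$.
\begin{itemize}
\item[(i)] We have $\pi_1(N_a^{\reg})\simeq G_a\simeq B_a$. Moreover $B_\delta=B$.
\item[(ii)] There are a point $v_a$ with $Z_{v_a}=V^a$, a small ball $\Omega$ centered
at $v_a$ with $f(\Omega)\subseteq N_a$, and a basepoint in $\Omega^{\reg}$ lying under
this sheet, such that $\pi_1(\Omega^{\reg})=B_a\cap P$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{bound}, the transition functions $g_{\theta,\theta'}$, for
$\theta\le\theta'$ in $I$, take their values in $[1,a]$ on $N_a$. By \eqref{rel}, they
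satisfy the cocycle identity in $G_a$. They thus define a principal $G_a$-covering of
$N_a^{\reg}$, with connected sheets $(N_a\cap X_\theta)\times\{g\}$. It maps to $\tX$ by
$(y,g)\mapsto g\,\iota_\theta(y)$.

This covering is connected. Indeed, all transition functions are trivial at the
point of $N_a$ with eigenvalues in $\{1/2,3\}$. So the component containing the sheet
$(\theta,g)$ depends only on $g$. By Lemma \ref{balanced}, it is the same for $g$ and
$g[u]$ whenever $u\pq a$. The monodromy therefore factors as
\[
\pi_1(N_a^{\reg})\twoheadrightarrow G_a\twoheadrightarrow B_a\subseteq B.
\]

Let $x_a$ be the center of $N_a$ for the marked points $0$ and $3$. The flow acts on the
eigenvalues in $D$ by $z\mapsto e^{-t}z$, so it preserves $N_a^{\reg}$ and
$N_a\cap X_0$. Choose a small ball $\Omega$, centered at some $v_a\in f^{-1}(x_a)$, with
$f(\Omega)\subseteq N_a$. Take a basepoint $y\in N_a\cap X_0$ whose forward trajectory
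stays in $f(\Omega)$. Translating $\Omega$ by $W$, we may assume that $\iota_0(y)$ lies
above $\Omega$. The flow pushes every loop into $f(\Omega)$, so
\[
\pi_1(f(\Omega)^{\reg},y)\twoheadrightarrow\pi_1(N_a^{\reg},y).
\]
A loop in $f(\Omega)^{\reg}=W_{v_a}\backslash\Omega^{\reg}$ has monodromy in $P$ exactly
when it lifts to a loop in $\Omega^{\reg}$. By \eqref{retract}, $\pi_1(\Omega^{\reg})$
injects into $P$. So $\pi_1(f(\Omega)^{\reg},y)$ injects into $B$. The three
surjections are therefore isomorphisms, and $B_a\cap P=\pi_1(\Omega^{\reg})$.

The image of $B_a$ in $W$ is $W_{v_a}$, so $Z_{v_a}\subseteq V^a$. Both spaces have
codimension $\ell(a)$, the multiplicity of $0$ in $\sigma(x_a)$, so they are equal.
Finally $v_\delta=0$, and a ball centered at $0$ carries all of $B$.
\end{proof}

The next statement drives the induction.

\begin{prop}\label{key}
Let $a,a'\in S$ with $V^{a'}\not\subseteq V^a$. There are $u\prec a$ and $g\in B_a$
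such that
\[
B_a\cap B_{a'}\cap P\subseteq gB_ug^{-1}.
\]
\end{prop}

\begin{proof}
Let $\Omega$ be the ball around $v_a$ given by Proposition \ref{local}. By
\eqref{retract}, $\kappa$ induces a retraction $\kappa_*:P\to B_a\cap P$. So it is enough
to prove that $\kappa_*(B_{a'}\cap P)\subseteq gB_ug^{-1}$.

By Steinberg's theorem, $V^a=Z_{v_a}$ is an intersection of reflecting hyperplanes, and
$V^{a'}=Z_{v_{a'}}$ is the smallest such intersection containing $v_{a'}$. So
$v_{a'}\notin V^a$. The point $v:=\kappa(v_{a'})$ then lies in $\Omega\setminus V^a$, and
$Z_v\supsetneq V^a$. Thus $x:=f(v)$ lies in $N_a$, and $0$ has multiplicity less than
$\ell(a)$ in $\sigma(x)$.

Choose an interval $I'\subseteq I$ whose rays miss the non-zero eigenvalues of $x$. Let
$O'\subseteq O$ be a union of tiny discs, centered at $0$ and at these eigenvalues. Let
$N'\subseteq N_a$ be the component of $x$ in $X_{O'}$. Lemma \ref{bound}, applied to $N'$
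and $I'$, gives an element $u$ with $\ell(u)<\ell(a)$. It is a value of a transition
function on $N_a$, so $u\prec a$.

Over $N'^{\reg}$, the principal $B_a$-covering of $N_a^{\reg}$ has transition functions in
$B_u$. Consequently, if loops in $N'^{\reg}$ are joined to the basepoint by one fixed
path in $N_a^{\reg}$, their monodromies all lie in one conjugate $gB_ug^{-1}$, with
$g\in B_a$.

By Proposition \ref{local}, the elements of $B_{a'}\cap P$ are represented by loops in
$\Omega'^{\reg}$, joined to the basepoint by one fixed path in $V^{\reg}$. Here $\Omega'$
is a small ball centered at $v_{a'}$. We may shrink it radially until
$f\kappa(\Omega')\subseteq N'$. Then $f\kappa$ takes the loops into $N'^{\reg}$ and the path
into $N_a^{\reg}$, and the result follows.
\end{proof}

\section{The lattice property}\label{sec:lattice}

For $g,g'\in B_a$, write $g\le g'$ when $g^{-1}g'\in B_a^+$. This relation is invariant
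under left multiplication. By Lemma \ref{balanced}, it is also invariant under right
multiplication by $a$, and every $g\in B_a$ satisfies $a^{-k}\le g\le a^k$ for large $k$.

The following is a standard piece of Garside theory. Given the presentation
$B_a\simeq G_a$, it is purely algebraic. A proof is included in the appendix.

\begin{prop}\label{garside}
Assume that $[1,a]$ is a lattice.
\begin{itemize}
\item[(i)] The relations \eqref{rel}, together with $[1]=1$, present the monoid $B_a^+$.
\item[(ii)] A sequence in $B_a^+$ whose product lies in $[1,a]$ is a composable sequence
of elements of $[1,a]$. In particular, the interval from $1$ to $a$ in $(B_a,\le)$ is
$([1,a],\pq)$.
\item[(iii)] $(B_a,\le)$ is a lattice.
\end{itemize}
\end{prop}

\begin{lemma}\label{ideal}
Assume that $[1,a]$ is a lattice. Let $u\prec a$, $g\in B_a$ and $m\ge1$. Then the set
$A:=\{s\pq a\mid s^m\in gB_ug^{-1}\}$ has an upper bound $b\prec a$.
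\end{lemma}

\begin{proof}
Put
\[
J:=\{t\in B_a\mid t\le gu^k\text{ for all large }k\}.
\]
By Lemma \ref{balanced} applied to $u$, every element of $B_u$ is bounded above by all
large powers of $u$. So $J$ is stable under left multiplication by $gB_ug^{-1}$.

The set $J$ contains $a^j$ for $j\ll0$, but not for $j\gg0$. Otherwise we would have
$ga\le a^j\le gu^k$ for some $j$ and $k$, so $a\le u^k$. By \eqref{inter} and Proposition
\ref{garside}(i), the map $s\mapsto V^s$ on $[1,a]$ extends to a morphism from $B_a^+$ to
the monoid of subspaces of $V$ under intersection. We would get $V^u\subseteq V^a$,
contradicting $\ell(u)<\ell(a)$.

Let $j$ be maximal with $a^j\in J$. For $s\in A$, we have $sa^j\le s^ma^j\in J$. So for
large $k$, the element
\[
b:=a\wedge gu^ka^{-j}
\]
is an upper bound of $A$. As $1\in A$, it lies in $[1,a]$. If $b=a$, then
$a^{j+1}\le gu^k$, which contradicts the choice of $j$.
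\end{proof}

\begin{theo}\label{lattice}
The poset $(S,\pq)$ is a lattice.
\end{theo}

\begin{proof}
We show by induction on $\ell(t)$ that $[1,t]$ is a lattice for each $t\in S$. This poset
is finite and has a greatest element, so it suffices to prove that no subset $A$ has two
distinct minimal upper bounds $a$ and $a'$.

Suppose that one does. Then $a,a'\prec t$, so $[1,a]$ and $[1,a']$ are lattices. By Lemma
\ref{wall}, $V^a\ne V^{a'}$. After possibly exchanging $a$ and $a'$, we have
$V^{a'}\not\subseteq V^a$. For every $s\in A$, the element $s^{|W|}$ lies in
$B_a\cap B_{a'}\cap P$. By Proposition \ref{key} and Lemma \ref{ideal}, $A$ has an upper
bound $b\prec a$. This contradicts the minimality of $a$.
\end{proof}

Proposition \ref{garside} now applies to $a=\delta$. In particular, $(B,\le)$ is a lattice,
and every sequence in $B_\delta^+$ with product $\delta$ is a label.

\section{The universal cover}\label{sec:cover}

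We prove Theorem \ref{eigen}. Let $E:=V^{\reg}\cap\ker(w-\zeta)$. It is a hyperplane
complement, hence connected. Write $\zeta=e^{\ii\omega/h}$ with $\omega\in2\pi\mathbb{Q}$,
so that $E$ is the fixed locus of $wr_\omega$ in $V^{\reg}$. Choose $\tx_0\in\tX$ above
$E$, and $\rho\in B$ above $w$ such that $T:=\rho r_\omega$ fixes $\tx_0$. Let $Y$ be the
fixed locus of $T$ in $\tX$.

Over $E$, the map $T$ is a lift of the identity. So $Y$ is a union of components of the
preimage of $E$, and it is enough to prove that $Y$ is contractible. When $w=\zeta=1$,
one may take $\omega=0$, and then $Y=\tX$.

Let $\tx\in\tX$, with image $x\in X$. For each $\theta$ such that $x\in X_\theta$, define
$\beta_{\tx}(\theta)\in B$ by
\[
\tx=\beta_{\tx}(\theta)\,\iota_\theta(x).
\]
Then $\beta_{\tx}(\theta')=\beta_{\tx}(\theta)g_{\theta,\theta'}(x)$. So $\beta_{\tx}$ is
non-decreasing, and $\beta_{\tx}(\theta+2\pi)=\beta_{\tx}(\theta)\delta$. From the
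definition of $\iota_\theta$, we also get
\begin{equation}\label{equiv}
\beta_{T\tx}(\theta+\omega)=\rho\,\beta_{\tx}(\theta).
\end{equation}

Let $\Gamma$ be the discrete group $2\pi\Z+\omega\Z$. Fix $2n+1$ real numbers
$\alpha_1,\dots,\alpha_{2n+1}$, distinct modulo $\Gamma$.

\begin{defi}
A function $\beta:F\to B$ is \emph{admissible} if $F$ is a non-empty union of some of the
cosets $\alpha_j+\Gamma$, if $\beta$ is non-decreasing, and if
\[
\beta(\theta+2\pi)=\beta(\theta)\delta,\qquad\beta(\theta+\omega)=\rho\,\beta(\theta).
\]
We then put $Y_\beta:=\{\tx\in Y\mid\beta_{\tx}\text{ is defined on $F$ and equals $\beta$ there}\}$.
\end{defi}

For $\tx\in Y$, let $\varepsilon(\tx,\theta)$ be the distance from $\sigma(x)$ to $R_\theta$.
This continuous function is positive exactly where $\beta_{\tx}(\theta)$ is defined. Since
$r_\omega x=x$, it is $\Gamma$-periodic in $\theta$, and it vanishes on at most $n$ cosets.
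Restricting $\beta_{\tx}$ to those $\alpha_j+\Gamma$ on which it is defined gives, by
\eqref{equiv}, an admissible function.

\begin{lemma}\label{good}
For every admissible $\beta$, the open set $Y_\beta$ is non-empty and contractible.
\end{lemma}

\begin{proof}
The points of $F$ in one period form a system of rays $\theta_0<\dots<\theta_k$. The
elements $\beta(\theta_{j-1})^{-1}\beta(\theta_j)$ lie in $B_\delta^+$ and have product
$\delta$, so they form a label. By Proposition \ref{rigid}, it is the label of exactly one
component $C$ of the corresponding set $X_O$. Hence
\[
\{\tx\in\tX\mid\beta_{\tx}|_F=\beta\}=\beta(\theta_0)\,\iota_{\theta_0}(C).
\]
This copy of $C$ is $T$-stable by \eqref{equiv}, and $Y_\beta$ is its fixed locus.

Mark each sector at the point of modulus $1$ on its bisector. The rotation of angle
$\omega$ preserves $O$ and the marked points, so it preserves the vector field
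$\phi(z)\partial_z$ from the proof of Proposition \ref{flow}. The equations
$du_j(\eta)=\phi(u_j)$ determine $\eta$, so $\eta$ is invariant under $r_\omega$. The
contraction therefore commutes with $T$. Its center lies in $Y_\beta$, and it restricts to
a contraction of $Y_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Cover $Y$ by the sets $Y_\beta$ for which $F$ is a single coset. By Lemma \ref{good}, the
simplices of the nerve $\CN$ are exactly the admissible functions, faces being
restrictions, and all non-empty intersections are contractible. The complex $\CN$ is
locally finite because $S$ is finite. By the nerve theorem, \cite[Section 4.G]{hatcher},
a subordinate partition of unity defines a homotopy equivalence $\nu:Y\to\CN$. The point
$\nu(\tx)$ lies in the simplex given by $\beta_{\tx}$.

For $t\in\R$, put $\gamma_t(\theta):=\beta_{\tx_0}(\theta+t)$, and
\[
m_j(\tx,t):=\varepsilon(\tx,\alpha_j)\,\varepsilon(\tx_0,\alpha_j+t).
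\]
At most $2n$ of these $2n+1$ numbers vanish. On the union of the cosets
$\alpha_j+\Gamma$ with $m_j>0$, both $\beta_{\tx}$ and $\gamma_t$ are admissible. So is
their pointwise meet $\beta_{\tx}\wedge\gamma_t$, because left multiplication by $\rho$ and
right multiplication by $\delta$ are automorphisms of the lattice $B$. Let $\Psi_t(\tx)$ be
the point of the simplex $\beta_{\tx}\wedge\gamma_t$ whose barycentric coordinates are
proportional to the $m_j$. The $j$-th vertex is locally constant in $(\tx,t)$ wherever
$m_j>0$, so $\Psi:Y\times\R\to\CN$ is continuous.

Let $K\subseteq Y$ be compact. It is covered by finitely many $Y_\beta$. So there is $k$
such that $\delta^{-k}\le\beta_{\tx}(\alpha_j)\le\delta^k$ for all $\tx\in K$ and all $j$ for
which this value is defined.

For $t\gg0$, we have $\gamma_t(\alpha_j)\ge\delta^k$. Then $\Psi_t(\tx)$ lies in the simplex
given by $\beta_{\tx}$, so $\Psi_t|_K$ is linearly homotopic to $\nu|_K$. For $t\ll0$, we
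have $\gamma_t(\alpha_j)\le\delta^{-k}$. Then $\Psi_t(K)$ lies in the single simplex given
by $\gamma_t$.

The homotopy equivalence $\nu$ is thus null-homotopic on every compact set. So $Y$ is
connected and its homotopy groups vanish. Being a manifold, $Y$ is contractible.
\end{proof}

\section{The remaining groups}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{main}]
The space $V^{\reg}$ is the product of a vector space and of the hyperplane complements of
the irreducible factors. So we may assume that $W$ is irreducible and non-trivial. If it is
a duality group, apply Theorem \ref{eigen} with $w=\zeta=1$. Otherwise, by the
Shephard--Todd classification and the tables of degrees and codegrees (see \cite{lt}), one
of the following holds.
\begin{itemize}
\item $W$ has rank $2$. Then $V^{\reg}$ is the product of $\C^\times$ and of a punctured
plane.
\item $W=G(de,e,n)$ with $d,e\ge2$. It has the same reflecting hyperplanes as the duality
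group $G(de,1,n)$.
\item $W=G_{31}$. The Weyl group of type $E_8$ is a duality group. It contains an element
$w$ having a regular eigenvector with eigenvalue $\ii$, and $G_{31}$ is the centralizer of
$w$ acting on $\ker(w-\ii)$, see \cite{springer}. The reflecting hyperplanes of such a
centralizer are the traces of those of the ambient group, see \cite{dl} or
\cite[Chapter 11]{lt}. So Theorem \ref{eigen} applies. \qedhere
\end{itemize}
\end{proof}

\appendix

\section{Garside structures}

We prove Proposition \ref{garside}. Let $Q:=[1,a]$ and $\partial u:=u^{-1}a$. By Lemma
\ref{balanced}, $\partial$ permutes $Q$. Associativity \eqref{assoc} gives the following,
for $u,u'\in Q$. The pair $(u,u')$ is composable with product in $Q$ if and only if
$u'\pq\partial u$. In that case $\partial u=u'\partial(uu')$ and
$\partial(uu')\pq\partial u'$. Multiplication by $u$ is an isomorphism from $[1,\partial u]$
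onto the interval from $u$ to $a$.

Let $M$ be the monoid defined by the presentation in (i). It is graded by $\ell$, with
finitely many elements in each degree. The set $Q$ injects into $M$, since it injects
into $B$, and we drop the brackets. By \eqref{assoc}, the relations preserve the set of
composable words with product in $Q$. This proves (ii) with $M$ in place of $B_a^+$.

For $u\in Q$ and $(s,m)\in Q\times M$, put
\[
u*(s,m):=\bigl(ut,\ (t^{-1}s)\,m\bigr),\qquad\text{where }t:=\partial u\wedge s.
\]
We check that this defines an action of $M$. The element $1$ acts trivially. Suppose that
$u'\pq\partial u$, and put $t:=\partial u'\wedge s$ and $t':=\partial(uu')\wedge s$. Then
$t'\pq t$, and
\[
\partial u\wedge u't=u'\bigl(\partial(uu')\wedge t\bigr)=u't'.
\]
Hence
\[
u*(u'*(s,m))=\bigl(uu't',\ (t'^{-1}t)(t^{-1}s)\,m\bigr)=(uu')*(s,m).
\]

Write $m*(1,1)=(\hd(m),\tl(m))$. By induction, $m=\hd(m)\tl(m)$. Also $u\pq\hd(um)$, so an
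element of $Q$ left-divides $m$ if and only if it lies below $\hd(m)$. Setting
$t:=u^{-1}\hd(um)$, we have $m=t\,\tl(um)$. So $m$ is determined by $u$ and $um$, and $M$
is left cancellative.

In $M$ we have $ua=u\,\partial u\,\partial^2u=a\,\partial^2u$. So the equation
$ma=a\varphi(m)$ defines an endomorphism $\varphi$ of $M$. It is surjective and preserves
degrees, hence is bijective. If $mu=m'u$ with $u\in Q$, then $ma=m'a$, so $m=m'$. Thus $M$
is right cancellative as well. Since $Ma=aM$, every element left-divides a power of $a$.
By Ore's theorem, $M$ embeds in the group with the same presentation, which is
$G_a\simeq B_a$. This proves (i) and (ii).

For (iii), we use \cite[Lemma 2.1]{bez}: a finite bounded poset is a lattice as soon as any
two elements covering a common element have a join. Consider the left divisors of $a^k$ in
$M$. Two elements covering $m$ have the form $mu$ and $mu'$, with $u,u'\in Q$. By left
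cancellation and the property of $\hd$, their join is $m(u\vee u')$. So the divisors of
$a^k$ form a lattice. By translation, each interval from $a^{-k}$ to $a^k$ in $B_a$ is a
lattice. Each is an interval, hence a sublattice, of the next one, and their union is
$B_a$. So $B_a$ is a lattice. \qed

\end{document}
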